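\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title{Strong edge-coloring of bipartite graphs with given maximum degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An edge-coloring of a graph is {\em strong} if each color class is an induced matching. Faudree, Gy\'arf\'as, Schelp and Tuza conjectured that every bipartite graph with maximum degree $\Delta$ has a strong edge-coloring with $\Delta^2$ colors. Brualdi and Quinn Massey conjectured that $ab$ colors suffice when the two parts have maximum degrees $a\leq b$. We prove both conjectures asymptotically, with an error term that is nearly linear in the degree: $ab+O(a\ln^2 b)$ colors always suffice. We also prove their fractional versions exactly, for all degrees.
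\vspace{0.5cm}

\noindent
{\small{\em Mathematics Subject Classification}: 05C15, 05C70, 05D40.}\\
{\small{\em Key words and phrases}: Strong edge-coloring, induced matching, bipartite graph, maximum degree.}
\end{abstract}

\section{Introduction}
\subsection{Notation and definitions}

All graphs are finite and simple. We write $[n]=\{1,\ldots,n\}$, and use $N(v)$ and $d(v)$ for the neighborhood and the degree of a vertex $v$. If $G$ is bipartite with parts $X$ and $Y$, then $\Delta(X)$ and $\Delta(Y)$ are the largest degrees in these parts. An edge of such a graph is always written as $xy$ with $x\in X$ and $y\in Y$. For $F\subseteq E(G)$ and $A\subseteq X$, let $e_F(A)$ be the number of edges of $F$ with an end in $A$.

Two distinct edges {\em conflict} if they share an end or some edge of $G$ joins them. In a bipartite graph,
\begin{equation}\label{conf}
\mbox{\em distinct edges $xy$ and $x_1y_1$ conflict if and only if $x_1\in N(y)$ or $y_1\in N(x)$.}
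\end{equation}
An {\em induced matching} is a set of edges no two of which conflict. The {\em strong chromatic index} $\chi'_s(G)$ is the least number of induced matchings that cover $E(G)$. The {\em fractional strong chromatic index} $\chi'_{s,f}(G)$ is the least total weight of a nonnegative weighting of the induced matchings in which every edge is covered with weight at least $1$. Thus $\chi'_{s,f}(G)\leq\chi'_s(G)$. By~\eqref{conf}, greedy coloring gives
\begin{equation}\label{greedy}
\chi'_s(G)\leq 2\Delta(X)\Delta(Y)
\end{equation}
for every bipartite graph $G$.

\subsection{Previous results}

Erd\H{o}s and Ne\v{s}et\v{r}il conjectured in 1985 that $\chi'_s(G)\leq \frac54\Delta^2$ for every graph $G$ with maximum degree $\Delta$. Faudree, Gy\'arf\'as, Schelp and Tuza~\cite{FGST89,FGST90} proposed the bipartite analog.

\begin{conjecture}\label{CO1}
If $G$ is bipartite and has maximum degree $\Delta$, then $\chi'_s(G)\leq\Delta^2$.
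\end{conjecture}

As evidence, they showed that such a graph has an induced matching with at least $|E(G)|/\Delta^2$ edges, and that any set of pairwise conflicting edges in it has size at most $\Delta^2$. In 1993, Brualdi and Quinn Massey~\cite{BM} strengthened Conjecture~\ref{CO1} as follows.

\begin{conjecture}\label{CO2}
If $G$ is bipartite with parts $X$ and $Y$, then $\chi'_s(G)\leq\Delta(X)\Delta(Y)$.
\end{conjecture}

Complete bipartite graphs show that neither bound can be lowered, even for $\chi'_{s,f}$.

Steger and Yu~\cite{SY} verified Conjecture~\ref{CO1} for $\Delta=3$. Conjecture~\ref{CO2} was proved by Nakprasit~\cite{Nak} for $\Delta(X)=2$ and by Huang, Yu and Zhou~\cite{HYZ} for $\Delta(X)=3$. For large degrees, Hao, Yang and Yu~\cite{HYY} replaced the factor $2$ in~\eqref{greedy} by $1.676$. Davey, Hurley, de Joannis de Verclos, Kang and Volec~\cite{DHJKV} obtained slightly smaller factors with flag algebras.

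For arbitrary graphs with large $\Delta$, a series of improvements began with the bound $1.998\Delta^2$ of Molloy and Reed~\cite{MR97}. Wang~\cite{Wang} recently reached $1.3332\Delta^2$ by means of random star forests, and the preprint~\cite{EN} proves the bound $\frac54\Delta^2$ for $\Delta\geq 1275$. We know of no earlier result that gives a factor below $\frac54$ for all bipartite graphs of large maximum degree.

Our starting point is a theorem on a different parameter. Kostochka, Raspaud and Xu~\cite{KRX} proved that the {\em injective chromatic index} of a bipartite graph, that is, the least number of induced star forests covering its edges, is at most $\lceil 27\Delta\ln\Delta\rceil$. In each round of their proof, one part is sampled at rate $1/\Delta$, and every vertex of the other part with exactly one sampled neighbor keeps the edge to that neighbor. The Local Lemma shows that $O(\Delta\ln\Delta)$ rounds can cover all edges. They quote Conjectures~\ref{CO1} and~\ref{CO2} as background, but do not study them.

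\subsection{Our results}

We adapt the sampling scheme of~\cite{KRX} to strong edge-coloring. Our first result is the fractional version of Conjecture~\ref{CO2}, in a somewhat stronger form. Put
$$\sigma(G)=\max_{y\in Y}\sum_{x\in N(y)}d(x).$$

\begin{theorem}\label{frac}
Every bipartite graph $G$ with parts $X$ and $Y$ and with at least one edge has a random induced matching that contains each edge with probability exactly $1/\sigma(G)$. In particular,
$$\chi'_{s,f}(G)\leq\sigma(G)\leq\Delta(X)\Delta(Y).$$
\end{theorem}

Our main result gives Conjecture~\ref{CO2} itself up to a small additive term.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $a$ and $b$ be integers with $1\leq a\leq b$ and $b\geq2$. If $G$ is a bipartite graph with parts $X$ and $Y$ such that $\Delta(X)\leq a$ and $\Delta(Y)\leq b$, then
$$\chi'_s(G)\leq ab+Ca\ln^2 b.$$
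In particular, $\chi'_s(G)\leq\Delta^2+C\Delta\ln^2\Delta$ for every bipartite graph $G$ with maximum degree $\Delta\geq2$.
\end{theorem}

The relative error is $O(\ln^2b/b)$ whatever the value of $a$. This settles the asymptotic form of both conjectures, and only one of the two degrees has to be large.

\begin{corollary}\label{asym}
The largest strong chromatic index of a bipartite graph whose parts have maximum degrees $a$ and $b$ is $(1+o(1))ab$ as $\max\{a,b\}\to\infty$.
\end{corollary}

We have not been able to remove the additive term, so we do not prove the exact statements of Conjectures~\ref{CO1} and~\ref{CO2}.

As in~\cite{KRX}, we run $O(a\ln b)$ independent rounds, sample $Y$ at a rate of order $1/a$ in each of them, and apply the Local Lemma. Three changes are needed to avoid losing a constant factor. First, no vertex of $X$ is left out of a round: a vertex that the sample does not serve uses its first neighbor in a random order of $Y$. Second, a vertex with two sampled neighbors is not discarded, and is usually allowed to choose between them. These choices let us offer every edge exactly the same number of rounds. Third, the edges are spread evenly over the rounds, so that each round needs only $O(b/\ln b)$ colors.

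Several ingredients are known from elsewhere. Taking the first element of a set in a common random order is min-wise hashing~\cite{BCFM}. Equalizing coin flips are standard in probabilistic coloring~\cite{MRbook}, and we distribute the edges by the method of Beck and Fiala~\cite{BF}. As mentioned above, random star forests were already applied to strong edge-coloring in~\cite{Wang}.

Section~2 contains the short proof of Theorem~\ref{frac}. Section~3 describes and analyzes a single round, and Section~4 combines the rounds to prove Theorem~\ref{main}.

\section{Fractional colorings}

Fix a linear order $<$ on $Y$. The {\em first neighbor} of a non-isolated vertex $x\in X$ is the least element of $N(x)$. The edges joining the vertices of $X$ to their first neighbors form a star forest $F_<$. This forest need not be induced, but it has the following property:
\begin{equation}\label{first}
\mbox{\em if $xy\in F_<$ conflicts with an edge $x_1y_1$ and $y_1\leq y$, then $x_1\in N(y)$.}
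\end{equation}
Indeed, by~\eqref{conf} we only need to consider the case $y_1\in N(x)$. In this case $y_1=y$, because $y$ is the first neighbor of $x$. So again $x_1\in N(y)$.

\medskip
{\bf Proof of Theorem~\ref{frac}.}
Let $\sigma=\sigma(G)$. For a given order $<$, we assign to each edge $xy\in F_<$ a set of $d(x)$ colors from $[\sigma]$ so that conflicting edges get disjoint sets. To do this, treat the edges of $F_<$ in nondecreasing order of their ends in $Y$. Every vertex of $X$ lies on at most one edge of $F_<$. Hence by~\eqref{first}, the earlier edges that conflict with $xy$ carry at most
$$\sum_{x_1\in N(y)-x}d(x_1)\leq\sigma-d(x)$$
colors in total. So $d(x)$ colors are available for $xy$.

Now choose the order $<$ and a color $c\in[\sigma]$ uniformly and independently. The edges that received $c$ form an induced matching of $G$. An edge $xy$ belongs to $F_<$ with probability $1/d(x)$, and in that case it receives $c$ with probability $d(x)/\sigma$. Thus it lies in the matching with probability $1/\sigma$. Giving each induced matching $\sigma$ times its probability as its weight shows that $\chi'_{s,f}(G)\leq\sigma$.\qed

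\section{A single round}

Throughout this section, $G$ is a bipartite graph with parts $X$ and $Y$ in which
\begin{equation}\label{reg}
\mbox{\em $d(x)=a$ for all $x\in X$, and $d(y)\leq b$ for all $y\in Y$.}
\end{equation}

\subsection{Patterns and their colorings}

Let $T\subseteq Y$; later $T$ will be the sample. For distinct $y,y'\in T$, put $I(y,y')=N(y)\cap N(y')$, and let $W(y,y')$ be the set of vertices in $N(y)\cup N(y')$ that have a neighbor in $T-\{y,y'\}$. Call $\{y,y'\}$ a {\em couple} if
\begin{equation}\label{couple}
|I(y,y')|>b/4,\qquad |W(y,y')|\leq b/4\qquad\mbox{and}\qquad |I(y,y')\cup W(y,y')|\leq b.
\end{equation}
Distinct couples are disjoint. Indeed, if $\{y,y'\}$ and $\{y,y''\}$ were couples with $y'\neq y''$, then the inclusion $I(y,y'')\subseteq W(y,y')$ would contradict~\eqref{couple}.

A vertex $y\in T$ is {\em good} if it belongs to a couple, or if at most $b/2$ vertices of $N(y)$ have a neighbor in $T-y$.

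\begin{defn}
A {\em pattern} is a triple $(T,S,<)$, where $T\subseteq Y$, $S$ is a set of good vertices of $T$, and $<$ is a linear order on $Y$. The set $L(x)$ of {\em options} of a vertex $x\in X$ is $N(x)\cap S$ if this set is nonempty. Otherwise $L(x)$ consists of the first neighbor of $x$. An edge $xy$ is {\em allowed} if $y\in L(x)$.
\end{defn}

Given a pattern, let $Y^*$ consist of $T$ and the first neighbors of all vertices of $X$. Let $X_0$ be the set of all $x\in X$ such that $N(x)\cap T$ has at least two elements and is not a couple. The {\em control sets} of the pattern are the following subsets of $X$:

\smallskip
(a) $N(y)$, for each $y\in Y^*$;

(b) $I(y,y')\cup W(y,y')$, for each couple $\{y,y'\}$;

(c) $N(y)\cap X_0$, for each $y\in S$.

\smallskip\noindent
If $y$ belongs to a couple $\{y,y'\}$, then $N(y)\cap X_0\subseteq W(y,y')$. If $y\in S$ belongs to no couple, then $|N(y)\cap X_0|\leq b/2$ because $y$ is good. Together with~\eqref{reg} and~\eqref{couple}, this shows that
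\begin{equation}\label{sizes}
\mbox{\em all control sets have size at most $b$, and those of type {\rm (c)} have size at most $b/2$.}
\end{equation}
Since $S\subseteq T\subseteq Y^*$ and the couples are disjoint,
\begin{equation}\label{few}
\mbox{\em each $x\in X$ lies in at most $3|N(x)\cap Y^*|$ control sets.}
\end{equation}

\begin{lemma}\label{color}
Let $k$ be a positive integer and $F$ a set of allowed edges of a pattern. Suppose that $e_F(A)\leq k$ for all control sets $A$ of types {\rm (a)} and {\rm (b)}, and $e_F(A)\leq k/2$ for all control sets $A$ of type~{\rm (c)}. Then $F$ is a union of $k$ induced matchings of $G$.
\end{lemma}

{\bf Proof.}
Partition $F$ into the sets
\begin{align*}
F_1&=\{xy\in F: y\in S,\ x\in X_0\},\\
F_2&=\{xy\in F: y\in S,\ N(x)\cap T\mbox{ is a couple}\},\\
F_3&=\{xy\in F: y\in S,\ N(x)\cap T=\{y\}\},\\
F_4&=\{xy\in F: y\notin S\}.
\end{align*}
We color them in this order with colors from $[k]$, giving distinct colors to conflicting edges.

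\smallskip
{\bf Step 1.} Form a digraph on $F_1$ with an arc from $xy$ to each other edge $x_1y_1\in F_1$ such that $x_1\in N(y)$. The outdegree of $xy$ is at most $e_F(N(y)\cap X_0)-1\leq k/2-1$. By~\eqref{conf}, any two conflicting edges of $F_1$ are joined by an arc in at least one direction. Therefore every nonempty subset of $F_1$ contains an edge that conflicts with at most $k-2$ others in this subset. So $F_1$ can be colored with $k$ colors.

\smallskip
{\bf Step 2.} Let $xy\in F_2$, say $N(x)\cap T=\{y,y'\}$, and let $x_1y_1\in F_1\cup F_2$ conflict with $xy$. By~\eqref{conf}, either $x_1\in N(y)$ or $y_1\in N(x)\cap S\subseteq\{y,y'\}$. In both cases $x_1\in N(y)\cup N(y')$. Since $x_1$ has at least two neighbors in $T$, it belongs to $I(y,y')\cup W(y,y')$. This control set also contains $x$. Hence $xy$ conflicts with at most $k-1$ edges of $F_1\cup F_2$, and we can color $F_2$ greedily.

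\smallskip
{\bf Step 3.} Let $xy\in F_3$, and let $x_1y_1\in F_1\cup F_2\cup F_3$ conflict with $xy$. If $y_1\in N(x)$, then $y_1=y$, because $y$ is the only neighbor of $x$ in $T$. So~\eqref{conf} gives $x_1\in N(y)$. As $e_F(N(y))\leq k$ and this count includes $xy$ itself, we can color $F_3$ greedily.

\smallskip
{\bf Step 4.} Treat the edges of $F_4$ in nondecreasing order of their ends in $Y$. If $xy\in F_4$, then $x$ has no neighbor in $S$, and $y$ is the first neighbor of $x$. In particular, $y\in Y^*$. Let $x_1y_1$ be an already colored edge that conflicts with $xy$. If $y_1\in S$, then $y_1\notin N(x)$, and so $x_1\in N(y)$ by~\eqref{conf}. Otherwise $y_1\leq y$, and $x_1\in N(y)$ by~\eqref{first}. Thus at most $e_F(N(y))-1\leq k-1$ colors are forbidden for $xy$.\qed

\subsection{Random patterns}

Let $\delta=1/60$, $p=\delta/a$ and $\gamma=\delta^2/4$. For every $y\in Y$, take three random variables $\xi_y,\eta_y,\tau_y$ uniformly distributed in $[0,1]$, all mutually independent. A {\em random pattern} is built from them as follows.

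\medskip
{\bf Step 1:} Let $T=\{y\in Y:\xi_y\leq p\}$.

{\bf Step 2:} For $y\in Y$, let $\theta(y)=\Pr[\,y\mbox{ is good}\mid y\in T\,]$. Let $S$ be the set of good vertices $y\in T$ with $\eta_y\leq(1-2\delta)/\theta(y)$.

{\bf Step 3:} Order $Y$ by increasing values of $\tau_y$. Ties have probability $0$ and are ignored.

\medskip
Given that $y\in T$, each vertex of $N(y)$ has a neighbor in $T-y$ with probability at most $ap=\delta$. By Markov's inequality, $1-2\delta\leq\theta(y)\leq1$. So the threshold in Step~2 lies between $1-2\delta$ and $1$, and
\begin{equation}\label{single}
\Pr[y\in S]=(1-2\delta)p\qquad\mbox{for every }y\in Y.
\end{equation}

\begin{lemma}\label{pair}
If $y$ and $y'$ are distinct neighbors of $x\in X$, then
$$\Pr\big[N(x)\cap S=\{y,y'\}\big]\geq(1-15\delta)p^2.$$
\end{lemma}

{\bf Proof.}
Condition on the event $y,y'\in T$, which has probability $p^2$. Write $I=I(y,y')$ and $W=W(y,y')$. Each vertex of $N(y)\cup N(y')$ lies in $W$ with probability at most $\delta$. So $x\in W$ with probability at most $\delta$, and by Markov's inequality $|W|>b/4$ with probability at most $8\delta$.

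The set $W-I$ is contained in the symmetric difference of $N(y)$ and $N(y')$, which has at most $2(b-|I|)$ elements. If $|I|=b$, then $W-I$ is empty. If $|I|<b$, then by Markov's inequality $|W-I|>b-|I|$ with probability at most $2\delta$. Thus with probability at least $1-11\delta$ we have
$$x\notin W,\qquad |W|\leq b/4\qquad\mbox{and}\qquad|I\cup W|\leq b.$$

Suppose these three conditions hold. The first says that $N(x)\cap T=\{y,y'\}$. If $|I|>b/4$, then $\{y,y'\}$ is a couple. If $|I|\leq b/4$, then $|I\cup W|\leq b/2$, and $I\cup W$ contains every vertex of $N(y)\cup N(y')$ with at least two neighbors in $T$. In both cases $y$ and $y'$ are good. Step~2 then puts both of them into $S$ with probability at least $(1-2\delta)^2$. Finally, $(1-11\delta)(1-2\delta)^2\geq1-15\delta$.\qed

\medskip
The first neighbor of $x$ falls into a given set $A\subseteq N(x)$ with probability exactly $|A|/a$. The next lemma says that the options of $x$ do better. This margin will absorb the random fluctuations over the rounds.

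\begin{lemma}\label{expand}
Let $x\in X$, $A\subseteq N(x)$ and $\alpha=|A|/a$. In a random pattern,
$$\Pr[L(x)\cap A\neq\emptyset]\geq\alpha+\gamma\alpha(1-\alpha).$$
\end{lemma}

{\bf Proof.}
After generating the pattern, pick $y^*$ uniformly from $L(x)$. For $y\in N(x)$, let $q(y)=\Pr[y^*=y]$. We first show that $q$ is almost uniform. Fix $y\in N(x)$, and let $n$ be the number of vertices of $S$ in $N(x)-y$. Since the order is independent of $S$,
$$q(y)=\frac1a\Pr[N(x)\cap S=\emptyset]+\mathbb{E}\left[\frac{\mathbf{1}_{y\in S}}{1+n}\right].$$
For every integer $n\geq0$,
$$1-\frac n2\leq\frac1{1+n}\leq1-\frac{\mathbf{1}_{n=1}}2 .$$
Since $S\subseteq T$, we have $\mathbb{E}[n\mathbf{1}_{y\in S}]\leq(a-1)p^2$. By Lemma~\ref{pair}, $\Pr[y\in S,\ n=1]\geq(a-1)(1-15\delta)p^2$. So by~\eqref{single},
$$(1-2\delta)p-\frac{(a-1)p^2}2\leq\mathbb{E}\left[\frac{\mathbf{1}_{y\in S}}{1+n}\right]\leq(1-2\delta)p-\frac{(a-1)(1-15\delta)p^2}2 .$$
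Neither bound depends on $y$. Therefore $|q(y)-q(y')|\leq 15\delta^3/(2a)$ for all $y,y'\in N(x)$. There are $a^2\alpha(1-\alpha)$ pairs $(y,y')$ with $y\in A$ and $y'\in N(x)-A$, and hence
\begin{equation}\label{e1}
\Pr[y^*\in A]-\alpha=\frac1a\sum_{y\in A}\ \sum_{y'\in N(x)-A}\big(q(y)-q(y')\big)\geq-\frac{15}2\delta^3\alpha(1-\alpha).
\end{equation}

For each of these pairs, Lemma~\ref{pair} shows that with probability at least $(1-15\delta)p^2/2$ we have $L(x)=\{y,y'\}$ and $y^*=y'$. These events are pairwise disjoint, so
\begin{equation}\label{e2}
\Pr[y^*\notin A,\ L(x)\cap A\neq\emptyset]\geq\frac{1-15\delta}2\,\delta^2\alpha(1-\alpha).
\end{equation}
Adding~\eqref{e1} and~\eqref{e2} gives
$$\Pr[L(x)\cap A\neq\emptyset]-\alpha\geq\left(\frac12-15\delta\right)\delta^2\alpha(1-\alpha)=\gamma\alpha(1-\alpha),$$
as claimed.\qed

\section{Combining the rounds}

\subsection{Tools}

We use the symmetric Local Lemma and a form of the Chernoff bounds that follows directly from~\cite[Theorem~2.1]{JLR}.

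\begin{theorem}[Lov\'asz Local Lemma~\cite{EL,Sp}]\label{LLL}
Suppose that each event in a finite family has probability at most $q$ and is mutually independent of all but at most $D$ of the others. If $eq(D+1)<1$, then with positive probability none of the events occurs.
\end{theorem}

\begin{theorem}[Chernoff bounds]\label{Cher}
Let $Z$ be a binomial random variable, $M>0$ and $0<\varepsilon\leq1$. If $\mathbb{E}Z\geq(1+\varepsilon)M$, then $\Pr[Z<M]\leq e^{-\varepsilon^2M/4}$. If $\mathbb{E}Z\leq(1-\varepsilon)M$, then $\Pr[Z>M]\leq e^{-\varepsilon^2M/4}$.
\end{theorem}

We also need a well-known variant of the Beck--Fiala theorem~\cite{BF}. We include its proof.

\begin{lemma}\label{round}
Let $m$ and $t$ be positive integers, and let a finite set $P$ be partitioned into blocks of size $m$. Let $R_1,\ldots,R_\ell$ be subsets of $P$ such that each element lies in at most $t$ of them. Then one can select exactly one element from each block so that every $R_i$ contains at most $|R_i|/m+2t$ selected elements.
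\end{lemma}

{\bf Proof.}
We modify a function $z:P\to[0,1]$, initially equal to $1/m$ everywhere, keeping its sum on every block equal to $1$. Call $u\in P$ {\em floating} if $0<z(u)<1$, and call $R_i$ {\em active} if it has more than $2t$ floating elements.

Suppose there are $f>0$ floating elements. A block that contains one of them contains at least two, so there are at most $f/2$ such blocks. Counting incidences shows that fewer than $f/2$ sets $R_i$ are active. Hence there is a nonzero function $w$, supported on the floating elements, whose sum is $0$ on every block and on every active set. Add to $z$ the largest multiple of $w$ that keeps all values in $[0,1]$. At least one element stops floating, and the values of non-floating elements do not change.

Repeat this until $z$ takes only the values $0$ and $1$, and select the elements with value $1$. At the first moment when $R_i$ is not active, the sum of $z$ on $R_i$ is still $|R_i|/m$. Afterwards at most $2t$ of its values change, each by less than $1$ in total.\qed

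\subsection{Proof of Theorem~\ref{main}}

Let
$$m=\lceil 320\gamma^{-2}\ln b\rceil\qquad\mbox{and}\qquad r=\lceil120\ln b\rceil.$$
For bounded $b$, the theorem follows from~\eqref{greedy} when $C$ is large enough. So we assume that $b$ is large, and in particular that $m\leq b$. Attaching new leaves to vertices of $X$ does not decrease $\chi'_s$. So we also assume that~\eqref{reg} holds.

Generate $am$ independent random patterns, one for each {\em round} $j\in[am]$. Note that $am\leq b^2$. We write $T_j$, $Y^*_j$, $L_j(x)$ and $\tau_{j,y}$ for the objects of round $j$, and put
$$Q_j=\Big\{y\in Y:\tau_{j,y}\leq\frac{20\ln b}a\Big\}.$$
For $x\in X$, let $B(x)$ be the event that at least one of the following happens:

\smallskip
(i) $N(x)\cap Q_j=\emptyset$ for some $j$;

(ii) $|N(x)\cap(T_j\cup Q_j)|>r$ for some $j$;

(iii) some $A\subseteq N(x)$ meets $L_j(x)$ for fewer than $m|A|$ values of $j$.

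\smallskip\noindent
We claim that
\begin{equation}\label{bad}
\Pr[B(x)]\leq3b^{-18}.
\end{equation}

For a fixed $j$, the probability that $N(x)\cap Q_j=\emptyset$ is at most $e^{-20\ln b}=b^{-20}$; it is $0$ if $a\leq20\ln b$. The variable $|N(x)\cap(T_j\cup Q_j)|$ is binomial with mean $\mu\leq\delta+20\ln b\leq21\ln b$. So it exceeds $r$ with probability at most $(e\mu/r)^r\leq2^{-r}\leq b^{-20}$. Summing over $j$, we see that each of (i) and (ii) has probability at most $b^{-18}$.

For (iii), the sets $A=\emptyset$ and $A=N(x)$ can be ignored, because every $L_j(x)$ is nonempty. Fix any other $A\subseteq N(x)$, and let $s=\min\{|A|,a-|A|\}\geq1$.

\smallskip
{\bf Case 1:} $|A|\leq a/2$. The number of rounds in which $L_j(x)$ meets $A$ is binomial. By Lemma~\ref{expand}, its mean is at least $(1+\gamma/2)ms$. By Theorem~\ref{Cher}, it is less than $ms=m|A|$ with probability at most $e^{-\gamma^2ms/16}\leq b^{-20s}$.

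\smallskip
{\bf Case 2:} $|A|>a/2$. Let $\alpha=|A|/a$. By Lemma~\ref{expand}, $L_j(x)$ misses $A$ with probability at most $(1-\alpha)(1-\gamma\alpha)\leq(1-\gamma/2)s/a$. So the number of rounds in which this happens is binomial with mean at most $(1-\gamma/2)ms$. The set $A$ is as in (iii) exactly when this number exceeds $am-m|A|=ms$. By Theorem~\ref{Cher}, this again has probability at most $b^{-20s}$.

\smallskip
Each value of $s$ arises from at most $2a^s\leq2b^s$ sets $A$. So (iii) has probability at most $2\sum_{s\geq1}b^{-19s}\leq b^{-18}$. This proves~\eqref{bad}.

\medskip
The two vertices of a couple have a common neighbor. Hence whether a vertex $y$ is good in round $j$ depends only on which vertices within distance $4$ of $y$ belong to $T_j$. The numbers $\theta(y)$ are constants. It follows that $B(x)$ is determined by the random variables of the vertices within distance $5$ of $x$. So $B(x)$ is mutually independent of the events $B(x')$ with $x'$ at distance more than $10$ from $x$. At most $1+b+\cdots+b^{10}\leq b^{11}$ vertices lie within distance $10$ of $x$, and
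$$e\cdot3b^{-18}\cdot b^{11}<1.$$
By Theorem~\ref{LLL}, we can fix patterns for which no event $B(x)$ occurs.

Since (i) fails for every $x\in X$, all first neighbors in round $j$ lie in $Q_j$. Thus $Y^*_j\subseteq T_j\cup Q_j$. Since (ii) also fails,~\eqref{few} yields that
\begin{equation}\label{few2}
\mbox{\em in each round, each $x\in X$ lies in at most $3r$ control sets.}
\end{equation}

Next, fix $x\in X$. Take $m$ copies of every $y\in N(x)$, and join each copy to all rounds $j$ with $y\in L_j(x)$. Since (iii) fails, Hall's Theorem gives a matching that covers all copies. Doing this for each $x$, we obtain for every edge $xy$ a set $J(xy)$ of $m$ rounds in which $xy$ is allowed, such that
\begin{equation}\label{disj}
\mbox{\em for each $x\in X$, the sets $J(xy)$ with $y\in N(x)$ are pairwise disjoint.}
\end{equation}

It remains to choose one of these rounds for each edge. Let
$$P=\{(xy,j):xy\in E(G),\ j\in J(xy)\},$$
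where the $m$ pairs with the same edge form a block. For each round $j$ and each control set $A$ of that round, let
$$R(j,A)=\{(xy,j)\in P:x\in A\}.$$
By~\eqref{disj}, $|R(j,A)|\leq|A|$. By~\eqref{few2}, each element of $P$ lies in at most $3r$ of these sets. Apply Lemma~\ref{round} with $t=3r$, and let $E_j$ be the set of edges $xy$ for which $(xy,j)$ is selected. The sets $E_1,\ldots,E_{am}$ partition $E(G)$, the edges of $E_j$ are allowed in round $j$, and
$$e_{E_j}(A)\leq\frac{|A|}m+6r$$
for every control set $A$ of round $j$.

Put $k=\lceil b/m\rceil+12r$. By~\eqref{sizes}, the last bound is at most $k$ for types (a) and (b), and at most $k/2$ for type (c). So by Lemma~\ref{color}, each $E_j$ is a union of $k$ induced matchings of $G$. Therefore
$$\chi'_s(G)\leq amk\leq ab+am(12r+1).$$
Since $m$ and $r$ are both $O(\ln b)$, the theorem follows.\qed

\section{Concluding remarks}

1. Theorem~\ref{frac} implies that for any nonnegative weights on the edges of a bipartite graph, some induced matching carries at least a $1/(\Delta(X)\Delta(Y))$ fraction of the total weight. This contains both results of Faudree, Gy\'arf\'as, Schelp and Tuza quoted after Conjecture~\ref{CO1}.

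\medskip\noindent
2. The whole error term in Theorem~\ref{main} comes from rounding, which costs $O(\ln b)$ colors in each of $O(a\ln b)$ rounds. A proof of Conjecture~\ref{CO1} along these lines would have to avoid any such loss on $K_{\Delta,\Delta}$. The same applies to the $8$-cycle with each vertex replaced by $\Delta/2$ twins, which has $2\Delta^2$ edges and no induced matching of size $3$.

\medskip\noindent
3. Each round uses its own set of colors, so the proof does not apply to list coloring as it stands.

\medskip\noindent
4. In view of Theorem~\ref{frac}, it is natural to ask whether $\chi'_s(G)\leq\sigma(G)$ for every bipartite graph $G$. This would strengthen Conjecture~\ref{CO2}.

\begin{thebibliography}{99}

\bibitem{BF} J. Beck and T. Fiala, ``Integer-making'' theorems, {\em Discrete Appl. Math.} 3 (1981), 1--8.

\bibitem{BCFM} A. Z. Broder, M. Charikar, A. M. Frieze and M. Mitzenmacher, Min-wise independent permutations, {\em J. Comput. System Sci.} 60 (2000), 630--659.

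\bibitem{BM} R. A. Brualdi and J. J. Quinn Massey, Incidence and strong edge colorings of graphs, {\em Discrete Math.} 122 (1993), 51--58.

\bibitem{DHJKV} E. Davey, E. Hurley, R. de Joannis de Verclos, R. J. Kang and J. Volec, Strong edge-colouring via local flag algebras, preprint, 2026.

\bibitem{EL} P. Erd\H{o}s and L. Lov\'asz, Problems and results on 3-chromatic hypergraphs and some related questions, in: {\em Infinite and Finite Sets}, North-Holland, 1975, 609--627.

\bibitem{EN} {\em The Erd\H{o}s--Ne\v{s}et\v{r}il conjecture for graphs of large maximum degree}, preprint, arXiv:2612.29989, 2026.

\bibitem{FGST89} R. J. Faudree, A. Gy\'arf\'as, R. H. Schelp and Zs. Tuza, Induced matchings in bipartite graphs, {\em Discrete Math.} 78 (1989), 83--87.

\bibitem{FGST90} R. J. Faudree, A. Gy\'arf\'as, R. H. Schelp and Zs. Tuza, The strong chromatic index of graphs, {\em Ars Combin.} 29B (1990), 205--211.

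\bibitem{HYY} Y. Hao, T. Yang and X. Yu, Strong chromatic index of bipartite graphs, preprint, 2026.

\bibitem{HYZ} M. Huang, G. Yu and X. Zhou, The strong chromatic index of $(3,\Delta)$-bipartite graphs, {\em Discrete Math.} 340 (2017), 1143--1149.

\bibitem{JLR} S. Janson, T. \L uczak and A. Ruci\'nski, {\em Random Graphs}, Wiley, 2000.

\bibitem{KRX} A. Kostochka, A. Raspaud and J. Xu, Injective edge-coloring of graphs with given maximum degree, {\em European J. Combin.} 96 (2021), 103355; arXiv:2010.00429.

\bibitem{MR97} M. Molloy and B. Reed, A bound on the strong chromatic index of a graph, {\em J. Combin. Theory Ser. B} 69 (1997), 103--109.

\bibitem{MRbook} M. Molloy and B. Reed, {\em Graph Colouring and the Probabilistic Method}, Springer, 2002.

\bibitem{Nak} K. Nakprasit, A note on the strong chromatic index of bipartite graphs, {\em Discrete Math.} 308 (2008), 3726--3728.

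\bibitem{Sp} J. Spencer, Asymptotic lower bounds for Ramsey functions, {\em Discrete Math.} 20 (1977), 69--76.

\bibitem{SY} A. Steger and M.-L. Yu, On induced matchings, {\em Discrete Math.} 120 (1993), 291--295.

\bibitem{Wang} R. Wang, Strong edge coloring via random star forests, preprint, arXiv:2612.02357, 2026.

\end{thebibliography}

\end{document}
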